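\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem*{mainthm}{Theorem \ref{main}}

\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\kk}{\mathfrak k}
\newcommand{\ba}{\mathbf a}
\newcommand{\Mb}{\overline M}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tp}{\operatorname{top}}

\title{Mod $p$ representations of transcendental Gelfand--Kirillov dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
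Let $F$ be a local field of odd characteristic $p$. We compute the dimension of the vectors fixed by each principal congruence subgroup in a family of irreducible admissible supersingular mod $p$ representations of $SL_2(F)$ and $GL_2(F)$. The answer is given by Verlinde numbers of level $p-1$, and its exponent of growth, the Gelfand--Kirillov dimension, is a transcendental number. We deduce that every split reductive group over $F$, other than a torus, has an irreducible admissible representation of transcendental Gelfand--Kirillov dimension. In particular, a question of Henniart and Vign\'eras has a negative answer for all of these groups.
\end{abstract}

\section*{Introduction}

Let $F$ be a non-archimedean local field of residue characteristic $p$, and let $V$ be an irreducible admissible smooth representation of a reductive group over $F$. The principal congruence subgroups $K_n$ exhaust $V$ by finite-dimensional subspaces $V^{K_n}$. The exponential rate at which their dimensions grow is the basic measure of the size of $V$, and is called its Gelfand--Kirillov dimension.

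For complex representations, with $F$ of characteristic zero, the local character expansion shows that these dimensions are eventually polynomial. Henniart and Vign\'eras asked whether this holds in general: given an admissible representation of finite length over any field, and a sequence of Moy--Prasad subgroups $G_{x,r+n}$, is the dimension of the fixed vectors a polynomial in $p^n$ for large $n$? See \cite[Question 1.1]{HV}. They proved that it is for inner forms of general linear groups, whenever the coefficients have characteristic different from $p$.

Suppose now that the coefficients have characteristic $p$. Morra found the exact dimensions for $GL_2(\mathbb Q_p)$ in \cite{Mo}. For any $F$ of characteristic zero, the order of growth is that of a polynomial, because Iwasawa algebras are Noetherian with a good dimension theory: Emerton and Pa\v sk\=unas show in \cite[Proposition 2.18]{EP} that, along the $p^n$-th powers of a uniform subgroup, the dimension is comparable to $p^{dn}$ for an integer $d$. This integer has been determined or bounded for many representations of arithmetic interest, by Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS}, and recently by Sorgdrager \cite{So} and by Dotto and Le Hung \cite{DL}. Surveying the cases known at the time, in each of which the growth is governed by an integer, Vign\'eras suggested in \cite{Vi} that a Gelfand--Kirillov dimension might exist for all local fields and all coefficients.

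In this article we study the case where both $F$ and the coefficients have characteristic $p$. Here there is neither a character expansion nor a Noetherian ring. Pa\v sk\=unas constructed supersingular representations of $GL_2(F)$ in \cite{Pa}, but as far as we know the growth of none of them has been determined. Our central result, Theorem \ref{main}, is an exact formula for $\dim V^{K_n}$ in a family of irreducible supersingular representations. The exponent of growth turns out to be transcendental, Corollary \ref{trans}. So the polynomial law fails even as an order of magnitude, and a Gelfand--Kirillov dimension in the generality of \cite{Vi} cannot be integer-valued. Parabolic induction carries this conclusion to all split groups other than tori, Corollary \ref{split}.

The representations are reductions of integrable modules of level $p-1$ for the affine Lie algebra $\widehat{\mathfrak{sl}}_2$. That central extensions of loop groups act on such reductions goes back to Garland \cite{Ga2}. In characteristic zero, the coinvariants of integrable modules under congruence subalgebras were computed by Feigin, Kedem, Loktev, Miwa and Mukhin \cite{FKLMM}. Three things must be proved before their count says anything about irreducible smooth representations. The coinvariants must not grow on reduction modulo $p$. The reduction must remain irreducible for the affine algebra, which often fails beyond level one, as Lai has shown in \cite{Lai}. Finally it must remain irreducible for the abstract group $SL_2(F)$. Each step uses the particular level $p-1$.

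Our method needs $p$ to be odd, and it says nothing about fields of characteristic zero. We also do not prove that the exponent of growth exists, as a real number, for every irreducible admissible representation.

\section{Main results}

Throughout, $p$ is an odd prime, $k$ is an algebraically closed field of characteristic $p$, and $F=\mathbb F_q((t))$ with $q$ a power of $p$. Smooth representations are over $k$. We write $\mathcal S$ for the set of embeddings $\mathbb F_q\to k$. For a split reductive group $\mathbf G$ we write $K_n$ for the kernel of $\mathbf G(\mathbb F_q[[t]])\to\mathbf G(\mathbb F_q[t]/t^n)$. The \emph{Gelfand--Kirillov dimension} of an admissible representation $V$ is $\lim_n \frac1n\log_q\dim V^{K_n}$, when the limit exists.

Define a matrix $\mathsf T$, indexed by $0\le a,a'\le p-1$, and integers $d_a(n)$ by
\[
\mathsf T_{a,a'}=\begin{cases}(a+1)(a'+1)&\text{if }a+a'\le p-1,\\ (p-a)(p-a')&\text{otherwise,}\end{cases}
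\qquad d_a(n)=(\mathsf T^n)_{a,0}.
\]

\begin{thm}\label{main}
For every $\ba=(a_\sigma)\in\{0,\dots,p-1\}^{\mathcal S}$ there is an irreducible admissible supersingular representation $V_\ba$ of $SL_2(F)$ such that
\[ \dim V_\ba^{K_n}=\prod_{\sigma\in\mathcal S}d_{a_\sigma}(n)\qquad\text{for all }n\ge1. \]
\end{thm}

The largest eigenvalue of $\mathsf T$ determines the growth. Put
\[ \gamma_p=\log_p\left(\frac{p+1}{4\sin^2\frac{\pi}{2p+2}}\right). \]

\begin{cor}\label{trans}
There is a constant $C>0$, depending on $\ba$, with $\dim V_\ba^{K_n}\sim Cq^{\gamma_pn}$. The Gelfand--Kirillov dimension $\gamma_p$ of $V_\ba$ is transcendental, and $1<\gamma_p<3$.
\end{cor}

\begin{exa}
For $F=\mathbb F_3((t))$ and $\ba=0$ the dimensions are $1,14,76,552,\dots$, and $\gamma_3=\log_3(4+2\sqrt2)=1.748\ldots$. As $p\to\infty$, $\gamma_p$ tends to $3$.
\end{exa}

There is an equally explicit statement for the general linear group.

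\begin{cor}\label{gl2}
For every $\ba$ there is an irreducible admissible supersingular representation $\widetilde V_\ba$ of $GL_2(F)$, with trivial central character if $\ba=0$, such that
\[ \dim\widetilde V_\ba^{K_n}=\prod_\sigma d_{a_\sigma}(n)+\prod_\sigma d_{p-1-a_\sigma}(n)\qquad\text{for all }n\ge1. \]
\end{cor}

From the two rank one cases we deduce the following.

\begin{cor}\label{split}
Let $\mathbf G$ be a split connected reductive group over $F$ with $N\ge1$ positive roots. Then $\mathbf G(F)$ has an irreducible admissible representation $V$ of Gelfand--Kirillov dimension $\gamma_p+N-1$. For no point $x$ of the building and no $r>0$ is $\dim V^{G_{x,r+n}}$ eventually a polynomial in $p^n$.
\end{cor}

Theorem \ref{main} is proved in Section \ref{sec:irr}, subject to a vanishing statement which is established in Section \ref{sec:van}. The corollaries are deduced in Section \ref{sec:gk}.

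\section{The Weyl lattice}\label{sec:lattice}

In this section we fix notation for the affine Lie algebra, following \cite{Kac}, and define the lattices that we will reduce. Put $R=\mathbb Z_{(p)}$ and $\kappa=p+1$, and write $\ord$ for the $p$-adic valuation.

Let $\g$ be the Kac--Moody algebra of type $A_1^{(1)}$ over $\mathbb Q$. It is spanned by the degree derivation, a central element $\mathbf c$, and the elements $x_j=x\otimes t^j$, where $j\in\mathbb Z$ and $x$ runs through the standard basis $e,h,f$ of $\mathfrak{sl}_2$. The bracket is
\[ [x_i,y_j]=[x,y]_{i+j}+i\delta_{i,-j}\operatorname{tr}(xy)\,\mathbf c. \]
Let $\g_R$ be the $R$-span of $\mathbf c$ and the $x_j$. It has the subalgebras
\[ \kk_n^\pm=\mathfrak{sl}_2(R)\otimes t^{\pm n}R[t^{\pm1}]\quad(n\ge1),\qquad \n^+=Re_0+\kk_1^+,\qquad \n^-=Rf_0+\kk_1^-. \]
The positive roots are $\alpha+r\delta$ for $r\ge0$, and $-\alpha+r\delta$ and $r\delta$ for $r\ge1$, all of multiplicity one. We normalise $(\alpha,\alpha)=2$, and write $W$ for the Weyl group and $\rho$ for a Weyl vector. The Chevalley generators are $e_0,f_0$ for the simple reflection $s_1$, and $f_1,e_{-1}$ for $s_0$.

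Fix $0\le a\le p-1$ and put $b=p-1-a$. Let $L=L(a)$ be the irreducible $\g$-module of highest weight $\lambda$, where $\lambda(h_0)=a$ and $\lambda(\mathbf c)=p-1$. Its highest weight vector $v$ satisfies
\[ f_0^{a+1}v=e_{-1}^{b+1}v=0. \]
There is a positive definite symmetric form on $L$, the contravariant form, with $\langle v,v\rangle=1$, for which $e_j$ is adjoint to $f_{-j}$ and $h_j$ to $h_{-j}$. The usual lifts $\tilde s_0,\tilde s_1$ of the simple reflections, which are products of exponentials of Chevalley generators, preserve this form.

Write $x^{(m)}=x^m/m!$. By a theorem of Lepowsky and Primc \cite{LP}, the $p$-th powers of the series $\sum e_jz^j$ and $\sum f_jz^j$ vanish on $L$. So for $x\in\{e,f\}$, $m\ge p$ and $r\in\mathbb Z$,
\begin{equation}\label{LP}
\sum\ \prod_{j\in\mathbb Z}x_j^{(m_j)}=0\quad\text{on }L,
\end{equation}
where the sum is over families $m_j\ge0$ with $\sum m_j=m$ and $\sum jm_j=r$. The $x_j$ commute, and the sum is finite on each vector.

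\begin{defn}
Let $M=M(a)=U(\n^-)v$, where the enveloping algebra is taken over $R$. Let $\Mb=\Mb(a)=M\otimes_Rk$.
\end{defn}

Clearly $M$ is $\g_R$-stable, it meets each weight space in a lattice, and the form is $R$-valued on it. Although no divided powers appear in the definition, they come for free, as in Curtis's theory of restricted modules.

\begin{lem}\label{divided}
$M$ is stable under $\tilde s_0$, $\tilde s_1$, and all $e_j^{(m)}$ and $f_j^{(m)}$.
\end{lem}
\begin{proof}
Let $x$ be a Chevalley generator. The operators $(\operatorname{ad}x)^m/m!$ preserve $\g_R$, so $x^{(m)}M\subseteq\sum_{i\le m}U(\g_R)x^{(i)}v$. Now $i!$ is a unit for $i<p$, and $x^pv=0$. So $x^{(m)}M\subseteq M$, and hence $\tilde s_0,\tilde s_1$ preserve $M$. Up to sign, every $e_j$ and $f_j$ is conjugate to a Chevalley generator under the group they generate.
\end{proof}

Let $N^+$ be the affine group scheme over $R$ whose points in an $R$-algebra $A$ are the matrices in $SL_2(A[[t]])$ that are upper unitriangular modulo $t$. Define $N^-$ in the same way, with $t^{-1}$ and lower unitriangular matrices. Let $\mathcal D^\pm$ be the distribution algebra of $N^\pm$, that is, the graded dual of its coordinate ring. It contains $U(\n^\pm)$ and is generated by the divided powers of the Chevalley generators in $\n^\pm$, see \cite{Ga1,Ma2}. By Lemma \ref{divided}, $M=\mathcal D^-v$, so $\Mb$ is the usual Weyl module. It is the union of its Demazure modules, which are generated under $\mathcal D^+$ by the extremal vectors $\tilde wv$ and increase with $w\in W$ in the Bruhat order, see \cite{Ma1}.

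\section{Coinvariants}

In this section we show that the monomial basis of \cite{FKLMM}, which is of the type found by Meurman and Primc \cite{MP}, still spans modulo $p$.

Let $\Sigma=\{(0,-1)\}\cup\{(j,s)\mid j\ge1,\ s=-1,0,1\}$. Introduce variables $X_{j,s}$ for $(j,s)\in\Sigma$, where $X_{j,-1},X_{j,0},X_{j,1}$ stand for $f_{-j},h_{-j},e_{-j}$. A \emph{triangle} is a subset of $\Sigma$ of one of the forms
\begin{gather*}
\{(j,-1),(j+1,-1),(j+1,0)\},\qquad \{(j,-1),(j+1,0),(j+1,1)\},\\
\{(j,-1),(j,0),(j+1,1)\},\qquad \{(j,0),(j,1),(j+1,1)\}.
\end{gather*}
Call a monomial \emph{standard} if its exponents sum to at most $p-1$ over each triangle, the exponent of $X_{0,-1}$ is at most $a$, and that of $X_{1,1}$ is at most $b$. The following is proved in Sections 3.1 and 3.2 of \cite{FKLMM}.

\begin{thm}\label{fklmm}
For $n\ge1$, both $\dim_{\mathbb Q}L/\kk_n^-L$ and the number of standard monomials in the variables $X_{j,s}$ with $j<n$ are equal to $d_a(n)$.
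\end{thm}

The relations behind this theorem have degree exactly $p$, so their reduction needs some care.

\begin{prop}\label{coinv}
For $n\ge1$, $\dim_k\Mb/\kk_n^-\Mb\le d_a(n)$.
\end{prop}
\begin{proof}
The PBW filtration gives $\operatorname{gr}\Mb=k[X_{j,s}]/J$ for an ideal $J$ containing $X_{0,-1}^{a+1}$ and $X_{1,1}^{b+1}$. To a monomial $\prod_iX_{j_i,s_i}$ attach its \emph{type} $(\sum j_i,\sum s_i)$, and the vector
\[ \omega=\Big(\sum j_i^2,\ -\sum j_is_i,\ \sum s_i^2\Big)\in\mathbb Z^3. \]
Both are additive under multiplication. Order $\mathbb Z^3$ lexicographically.

Let $Y$ be a monomial of degree $p$ and type $(r,s)$, supported on a triangle in columns $j$ and $j+1$. Then $Y$ is the unique monomial of its degree and type with least $\omega$. Indeed, the first coordinate is least exactly when the $j_i$ differ by at most one, and this fixes the number of factors in each column. The second is then least exactly when column $j$ contains only the value $-1$ or column $j+1$ contains only the value $1$, and this fixes the sum of the $s_i$ in each column. The third is then least exactly when no column contains both $1$ and $-1$, and this fixes the monomial. All three conditions hold for $Y$.

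We claim that $Y$ is congruent modulo $J$ to a combination of other monomials of the same degree and type. If $r=0$ then $Y\in J$, so assume $r>0$. For $z\in\mathbb Q$ let $\xi=z^2e+zh-f=-\exp(-z\operatorname{ad}e)f$. Apply \eqref{LP} for $f$ to $v$, and then apply $\exp(-ze_0)$, which fixes $v$. We obtain
\begin{equation}\label{xi}
\sum\ \prod_{j\ge0}\xi_{-j}^{(m_j)}\,v=0\qquad\Big(\sum m_j=p,\ \ \sum jm_j=r\Big),
\end{equation}
an identity of polynomials in $z$. Every denominator here is a unit of $R$, except in the term $\xi_{-j}^p/p!$, which occurs when $r=pj$. In the restricted Lie algebra $\n^-\otimes\mathbb F_p[z]$, the elements $\xi_{-j},e_{-j},f_{-j}$ have $[p]$-th power zero, and $h_{-j}^{[p]}=h_{-pj}$. Since $x\mapsto x^p-x^{[p]}$ is semilinear,
\begin{equation}\label{jacobson}
\xi_{-j}^p\equiv z^{2p}e_{-j}^p+z^p(h_{-j}^p-h_{-pj})-f_{-j}^p\pmod{pU(\n^-)[z]}.
\end{equation}

Suppose $Y$ is the $p$-th power of a variable, so that $r=pj$. Multiplying \eqref{xi} by $p!$ gives $\xi_{-j}^pv=0$ in $\Mb[z]$, and \eqref{jacobson} shows that $Y\in J$.

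Suppose it is not. By the uniqueness above, no $p$-th power of a variable has type $(r,s)$. So if $p\mid r$ then $s\notin\{-p,0,p\}$. By \eqref{jacobson}, the coefficient of $z^{s+p}$ in the operator of \eqref{xi} therefore lies in $U(\g_R)$. As $e_0$ and $h_0$ preserve the PBW filtration, taking the symbol shows that $J$ contains $\sum\pm X^{\mathbf m}/\mathbf m!$, summed over all monomials of degree $p$ and type $(r,s)$. Each coefficient is a unit, and the claim follows.

A non-standard monomial either lies in $J$ or is divisible by some $Y$ as above. In the second case it is congruent to a combination of monomials of the same degree and type with larger $\omega$. There are finitely many monomials of each degree and type, so the standard monomials span $\operatorname{gr}\Mb$. The variables with $j\ge n$ act as zero on $\operatorname{gr}(\Mb/\kk_n^-\Mb)$, and the result follows from Theorem \ref{fklmm}.
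\end{proof}

We also record the size of these numbers.

\begin{lem}\label{growth}
We have
\[ d_a(n)=\frac2\kappa\sum_{j=1}^{p}\sin\frac{\pi j}\kappa\,\sin\frac{\pi j(a+1)}\kappa\left(\frac{(-1)^{j+1}\kappa}{4\sin^2(\pi j/2\kappa)}\right)^n. \]
In particular $d_a(n)\sim C_ap^{\gamma_pn}$ with $C_a>0$. Moreover $\gamma_p>1$.
\end{lem}
\begin{proof}
As noted in \cite[Section 3.2]{FKLMM}, $\mathsf T$ is the matrix of multiplication by $\sum_a(a+1)[a]$ in the Verlinde ring of level $p-1$. The characters of this ring are $[a]\mapsto\sin((a+1)\vartheta)/\sin\vartheta$, for $\vartheta=\pi j/\kappa$ and $1\le j\le p$. So $\mathsf T$ has orthonormal eigenvectors $\big(\sqrt{2/\kappa}\,\sin((a+1)\vartheta)\big)_a$, with eigenvalues
\[ \sum_{x=1}^{\kappa-1}\frac{x\sin x\vartheta}{\sin\vartheta}=\frac{(-1)^{j+1}\kappa}{4\sin^2(\vartheta/2)}. \]
This gives the formula, in which the term $j=1$ is positive and dominant. Finally $p^{\gamma_p}>\kappa^3/\pi^2>p$.
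\end{proof}

\section{The contravariant form}

In this section we prove that the Weyl modules of level $p-1$ are irreducible.

\begin{thm}\label{unimodular}
The contravariant form is non-degenerate on $\Mb$.
\end{thm}

The model for the proof is Jantzen's sum formula for reductive groups, \cite[II.8.19]{Ja}. We obtain the formula we need from the Laplacian on Lie algebra homology, together with the following statement, which is proved in Section \ref{sec:van}.

\begin{prop}\label{vanishing}
Let $\mu<\lambda$ be a dominant weight. Then $\operatorname{Tor}_i^{\mathcal D^-}(R,M)_\mu=0$ for all $i\ge0$.
\end{prop}

For an $R$-lattice $C$ with a positive definite rational form, let $g(C)$ be the valuation of its Gram determinant. Consider the formal series
\[ \Gamma=\sum_\nu g(M_\nu)e^\nu,\qquad \Delta=\prod_{\beta>0}(1-e^{-\beta}),\qquad A=\Delta\ch L=\sum_{w\in W}(-1)^{\ell(w)}e^{w(\lambda+\rho)-\rho}, \]
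where the last equality is the Weyl--Kac formula. A subscript $\mu$ denotes the coefficient of $e^\mu$. Put $c_\mu=\frac12(|\lambda+\rho|^2-|\mu+\rho|^2)$. This is a positive integer when $\mu<\lambda$ is dominant.

\begin{lem}\label{sum}
If $\mu<\lambda$ is dominant, then
\[ (\Delta\Gamma)_\mu=\sum_{\beta>0}\sum_{m\ge1}(\ord c_\mu-2\ord m)\,A_{\mu+m\beta}. \]
\end{lem}
\begin{proof}
Let $C_i=(\bigwedge^i\n^-\otimes M)_\mu$, with the Chevalley--Eilenberg differential $\partial$. Give $\n^-$ the form for which $e_{-j},f_{-j},h_{-j}$ are orthogonal of square lengths $1,1,2$, and give $C_i$ the induced form. Since $p$ is odd,
\[ \sum(-1)^ig(C_i)=(\Delta\Gamma)_\mu. \]
The Laplacian formula of Kostant, Garland and Kumar, \cite[Theorem 3.4.2]{Ku}, says that $\partial\partial^*+\partial^*\partial$ is multiplication by $c_\mu$ on $C_i\otimes\mathbb Q$. In particular the homology groups $H_i=Z_i/B_i$ have finite length.

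Let $C_i'$ be the orthogonal projection of $C_i$ to $Z_i^\perp$, and let $r_i$ be its rank. The map $\partial:C_i'\to B_{i-1}$ is an isomorphism which multiplies the form by $c_\mu$. Hence
\[ g(C_i)=g(Z_i)+g(C_i'),\qquad g(B_{i-1})=g(C_i')+r_i\ord c_\mu,\qquad g(B_i)=g(Z_i)+2\len H_i. \]
Taking the alternating sum,
\begin{equation}\label{torsion}
(\Delta\Gamma)_\mu=-\ord c_\mu\sum(-1)^ir_i-2\sum(-1)^i\len H_i.
\end{equation}
Now $\operatorname{rank}C_i=r_i+r_{i+1}$, and $\sum_i(-1)^ii\ch\bigwedge^i\n^-=-\Delta\sum_{\beta,m}e^{-m\beta}$. Therefore
\begin{equation}\label{ranks}
\sum(-1)^ir_i=\sum(-1)^ii\operatorname{rank}C_i=-\sum_{\beta,m}A_{\mu+m\beta}.
\end{equation}

It remains to compute the lengths. Let $\Theta=\sum_\nu\len(\mathcal D^-/U(\n^-))_\nu\,e^\nu$. The ring $R[N^-]$ is a polynomial ring on homogeneous coordinates $y_\beta$ dual to our basis of $\n^-$. A PBW monomial with exponents $\mathbf m$ pairs with $y^{\mathbf m'}$ to give $0$ if $|\mathbf m|<|\mathbf m'|$, and $\delta_{\mathbf m,\mathbf m'}\mathbf m!$ if $|\mathbf m|=|\mathbf m'|$. So $\Theta=\sum_{\mathbf m}\ord(\mathbf m!)\,e^{-\sum m_\beta\beta}$, which gives
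\[ \Delta\Theta=\sum_{\beta,m}(\ord m)\,e^{-m\beta}. \]
Consider the inclusion of normalised bar complexes
\[ U(\n^-)_+^{\otimes i}\otimes M\subseteq(\mathcal D^-_+)^{\otimes i}\otimes M, \]
where $+$ denotes the augmentation ideal. In weight $\mu$ both are bounded. The first has homology $H_i$, and the second is exact by Proposition \ref{vanishing}. The lengths of the quotient in degree $i$ have generating series $i\,\Theta(\Delta^{-1}-1)^{i-1}\ch L$, and the alternating sum of these series is $-\Theta\Delta^2\ch L=-\Delta\Theta A$. Hence
\[ \sum(-1)^i\len H_i=(\Delta\Theta A)_\mu=\sum_{\beta,m}(\ord m)\,A_{\mu+m\beta}. \]
Substituting this and \eqref{ranks} into \eqref{torsion} gives the result.
\end{proof}

The sum vanishes because $p\equiv-1$ modulo $\kappa$.

\begin{lem}\label{cancel}
If $\mu<\lambda$ is dominant, then $(\Delta\Gamma)_\mu=0$.
\end{lem}
\begin{proof}
Define $\varepsilon(x)=\pm1$ if $x\equiv\pm(a+1)\pmod{2\kappa}$, and $\varepsilon(x)=0$ for other integers $x$. This function is odd and $2\kappa$-periodic. For $\nu\le\lambda$, the description of $W$ as an infinite dihedral group gives $A_\nu=\varepsilon((\nu+\rho,\alpha))$ if $|\nu+\rho|^2=|\lambda+\rho|^2$, and $A_\nu=0$ otherwise. For $\nu=\mu+m\beta$, the condition on the norm says that
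\[ c_\mu=mm',\qquad\text{where } m'=(\mu+\rho,\beta)+\tfrac12m(\beta,\beta). \]
The coefficient in Lemma \ref{sum} is then $\ord m'-\ord m$. Put $u=(\mu+\rho,\alpha)$, so that $0<u<\kappa$.

For $\beta=r\delta$ we have $m'=r\kappa$. These roots contribute $\varepsilon(u)\sum_{mr\kappa=c_\mu}(\ord r-\ord m)$, which is zero by symmetry.

For $\beta=\pm\alpha+r\delta$ we have $m'-m=r\kappa\pm u$. So the real roots contribute
\[ \sum_{mm'=c_\mu,\ m<m'}(\ord m'-\ord m)\,\psi(m,m'), \]
where, with brackets denoting indicator functions and congruences taken modulo $\kappa$,
\[ \psi(m,m')=[m'-m\equiv u]\,\varepsilon(u+2m)+[m'-m\equiv-u]\,\varepsilon(u-2m). \]
The function $\psi$ depends only on $(m,m')$ modulo $\kappa$, and $\psi(-m,-m')=\psi(m,m')$. Also $\psi(m',m)=-\psi(m,m')$, because $m'-m\equiv\pm u$ implies $u\mp2m'\equiv-(u\pm2m)\pmod{2\kappa}$. The contribution is therefore half of the same sum taken over all positive $m,m'$ with $mm'=c_\mu$.

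On this set consider the involution $(p^ix,p^jy)\mapsto(p^jx,p^iy)$, where $p\nmid xy$. Modulo $\kappa$ it multiplies both entries by $(-1)^{i+j}$, so it preserves $\psi$. It changes the sign of $\ord m'-\ord m$. Hence the sum is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unimodular}]
We must show that $\Gamma=0$. If not, let $\mu$ be maximal with $\Gamma_\mu\ne0$. Then $\mu\ne\lambda$, since $\langle v,v\rangle=1$. The series $\Gamma$ is $W$-invariant by Lemma \ref{divided}, so $\mu$ is dominant. By maximality $(\Delta\Gamma)_\mu=\Gamma_\mu\ne0$, contradicting Lemma \ref{cancel}.
\end{proof}

This lets us pass from coinvariants to invariants.

\begin{cor}\label{lieinv}
We have $\Mb^{\n^+}=kv$. For $n\ge1$, the space $\Mb^{\kk_n^+}$ has dimension $d_a(n)$ and is spanned by the image of $M^{\kk_n^+}$.
\end{cor}
\begin{proof}
By Theorem \ref{unimodular}, the two spaces are dual to $\Mb/\n^-\Mb=k$ and to $\Mb/\kk_n^-\Mb$. The second has dimension at most $d_a(n)$, by Proposition \ref{coinv}. On the other hand $M^{\kk_n^+}$ is a saturated submodule of $M$, and its rank is $\dim L/\kk_n^-L=d_a(n)$.
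\end{proof}

\section{The smooth representations}

We now define $V_\ba$ and compute its fixed vectors. Write $x_+(g)$ and $x_-(g)$ for the upper and lower elementary matrices with entry $g$. Let
\[ \eta=\begin{pmatrix}0&1\\t&0\end{pmatrix},\qquad P_0(k)=SL_2(k[[t]]),\qquad P_1(k)=\eta P_0(k)\eta^{-1}. \]
The next lemma is a form of Garland's construction \cite{Ga2}.

\begin{lem}\label{action}
For $i=0,1$ there is an action $\varphi_i$ of $P_i(k)$ on $\Mb$, in which the elements $x_+(\sum g_jt^j)$ and $x_-(\sum g_jt^j)$ of $P_i(k)$ act by
\[ \prod_j\sum_mg_j^me_j^{(m)}\qquad\text{and}\qquad\prod_j\sum_mg_j^mf_j^{(m)}. \]
The two actions agree on $N^+(k)$. For $u\in k^\times$, the matrix $\diag(u,u^{-1})$ acts by $u^{h_0}$ under $\varphi_0$, and by $u^{h_0-(p-1)}$ under $\varphi_1$.
\end{lem}
\begin{proof}
Let $\mathcal O$ be the ring of Witt vectors of $k$, with fraction field $E$. The part of $L\otimes E$ of loop degree at most $D$ is a finite-dimensional module for $\mathfrak{sl}_2(E[t]/t^{D+1})$, on which the positive powers of $t$ act nilpotently. So $SL_2(E[[t]])$ acts on $L\otimes E$. The ring $\mathcal O[[t]]$ is local, so $SL_2(\mathcal O[[t]])$ is generated by elementary matrices. These act by the displayed formulas. Hence they preserve $M\otimes\mathcal O$, by Lemma \ref{divided}, and the action of $x_\pm(g)$ on $\Mb$ depends only on $g$ modulo $p$.

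An element of the kernel of $SL_2(\mathcal O[[t]])\to P_0(k)$ can be written as $x_-(g)w(u)w(1)^{-1}x_+(g')$, where $w(u)=x_+(u)x_-(-u^{-1})x_+(u)$, and $g,g',u-1$ are divisible by $p$. It therefore acts trivially on $\Mb$. This defines $\varphi_0$.

Conjugation by $\eta$ lifts to the involution
\[ e_j\mapsto f_{j+1},\qquad f_j\mapsto e_{j-1},\qquad h_j\mapsto-h_j+\delta_{j,0}\,\mathbf c \]
of $\g_R$. Twisting by it turns $M(a)$ into $M(b)$, and we define $\varphi_1$ by transporting the action $\varphi_0$ from $\Mb(b)$. The formulas for elementary and diagonal matrices follow. Finally, $N^+(k)$ is generated by $x_+(k[[t]])$ and $x_-(tk[[t]])$.
\end{proof}

Write $P_0,P_1$ for the corresponding subgroups of $SL_2(F)$, and $I_1=N^+(\mathbb F_q)$ for the pro-$p$ Iwahori subgroup. Each $\sigma\in\mathcal S$, applied to the coefficients of Laurent series, embeds $P_i$ in $P_i(k)$. So $P_i$ acts on
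\[ V_\ba=\bigotimes_{\sigma\in\mathcal S}\Mb(a_\sigma) \]
through $\bigotimes_\sigma\varphi_i\circ\sigma$. We have $\prod_\sigma\sigma(u)^{p-1}=1$ for $u\in\mathbb F_q^\times$, so by Lemma \ref{action} the two actions agree on $P_0\cap P_1$. Since $SL_2(F)$ is the amalgam of $P_0$ and $P_1$ along their intersection, \cite[II.1.4]{Se}, this makes $V_\ba$ a representation of $SL_2(F)$. We again write $v$ for the tensor product of the highest weight vectors.

Grade $\Mb$ by \emph{height}, giving a vector of weight $\nu$ the height of $\lambda-\nu$, and give $V_\ba$ the total grading. For a subspace $Y\subseteq V_\ba$, let $\tp Y$ be the span of the homogeneous components of greatest height of the non-zero elements of $Y$. Then $\dim\tp Y=\dim Y$. Moreover $\tp Y=V_\ba$ implies $Y=V_\ba$, by induction on the height. For $x\in\n^+$, write $x^\sigma$ for $x$ acting on the factor indexed by $\sigma$.

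\begin{lem}\label{leading}
Let $x$ be one of the basis vectors $e_j,h_j,f_j$ of $\n^+$, and let $\sigma\in\mathcal S$. Some element of the augmentation ideal of $k[I_1]$ acts on $V_\ba$ as $x^\sigma$ plus operators that lower the height by more than $x$ does. If $j\ge n\ge1$, it can be chosen in the augmentation ideal of $k[K_n]$.
\end{lem}
\begin{proof}
For $u\in\mathbb F_q$, let $g_u$ be $x_+(ut^j)$, $\diag(1+ut^j,(1+ut^j)^{-1})$ or $x_-(ut^j)$, according to the choice of $x$. By the construction of $\varphi_0$, the element $g_u-1$ acts as $\sum_{\sigma'}\sigma'(u)x^{\sigma'}$ plus operators that lower the height by more. The embeddings $\sigma'$ are linearly independent over $k$, so a linear combination of the $g_u-1$ is as required.
\end{proof}

\begin{prop}\label{fixed}
The representation $V_\ba$ is smooth, $V_\ba^{I_1}=kv$, and $V_\ba^{K_n}=\bigotimes_\sigma\Mb(a_\sigma)^{\kk_n^+}$ for all $n\ge1$.
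\end{prop}
\begin{proof}
The subgroup of $SL_2(\mathcal O[[t]])$ congruent to $1$ modulo $t^n$ fixes $M^{\kk_n^+}$, and it surjects onto the corresponding subgroup of $P_0(k)$. So by Corollary \ref{lieinv}, $K_n$ fixes $\bigotimes_\sigma\Mb(a_\sigma)^{\kk_n^+}$. These spaces exhaust $V_\ba$, which is therefore smooth.

Conversely, Lemma \ref{leading} shows that $\tp(V_\ba^{K_n})$ is killed by $x^\sigma$ for every $x\in\kk_n^+$ and every $\sigma$. It is thus contained in $\bigotimes_\sigma\Mb(a_\sigma)^{\kk_n^+}$, and comparing dimensions gives equality. In the same way $\tp(V_\ba^{I_1})\subseteq\bigotimes_\sigma\Mb(a_\sigma)^{\n^+}=kv$, and $I_1$ fixes $v$.
\end{proof}

\section{Irreducibility}\label{sec:irr}

In this section we show that $v$ generates $V_\ba$. Lemma \ref{leading} gives access only to the Lie algebra $\n^+$, and not to its divided powers, so we need to sharpen the statement that $\Mb$ is the union of its Demazure modules. The idea of using only the commuting operators $e_j$ and a sequence of extremal vectors is due to Feigin and Stoyanovsky \cite{FS}.

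Let $v_l=(\tilde s_1\tilde s_0)^lv\in M$ for $l\in\mathbb Z$.

\begin{prop}\label{sea}
$\Mb$ is the increasing union of the subspaces $k[e_0,e_1,e_2,\dots]\,v_l$, for $l\ge0$.
\end{prop}
\begin{proof}
Conjugation by $\tilde s_1\tilde s_0$ sends $e_j$ to $\pm e_{j+2}$ and $f_j$ to $\pm f_{j-2}$, and it fixes $h_j$ for $j\ne0$. Also $v_{-1}=\pm\tilde s_0f_0^{(a)}v=\pm e_{-2}^{(a)}e_{-1}^{(b)}v$. Therefore
\begin{equation}\label{extremal}
e_jv_l=0\ \ (j\ge2l),\qquad e_{2l-1}^{b+1}v_l=0,\qquad v_{l-1}=\pm e_{2l-2}^{(a)}e_{2l-1}^{(b)}v_l.
\end{equation}
Since $a,b<p$, the subspaces in the statement increase with $l$. Let $D$ be their union.

We first show, by induction on $j\ge1$, that $D$ is stable under $e_{-j}$. As the $e_i$ commute, it is enough to show that $e_{-j}v_{l-1}\in D$ for infinitely many $l\ge1$. Put
\[ r=-j+a(2l-2)+b(2l-1). \]
Increasing $l$ by one increases $r$ by $2(p-1)$, so $p\nmid r$ for infinitely many $l$. For such an $l$, apply \eqref{LP} to $v_l$, with $x=e$ and $m=p$. All the exponents $m_i$ are less than $p$, so each term is a unit times an ordinary monomial in the $e_i$. By \eqref{extremal}, in a non-zero term all indices are at most $2l-1$, and at most $b$ of them equal $2l-1$. So any $p-1$ of the indices have sum at most $r+j$. Hence all the indices exceed $-j$, except in the single term
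\[ e_{-j}e_{2l-2}^{(a)}e_{2l-1}^{(b)}v_l=\pm e_{-j}v_{l-1}. \]
The other terms lie in $D$ by induction, and so this one does too.

Next, $D$ is stable under every $e_j^{(m)}$. This is now clear for $m<p$. For $m\ge p$, the identity \eqref{LP} with $r=mj$ expresses $e_j^{(m)}$ through products of divided powers of smaller order, and we use induction on $m$.

Finally, $N^+$ is the product of its upper unitriangular subgroup and its lower triangular subgroup. The latter fixes $v_l$ for $l\ge0$, because $f_j$ and $h_j$ kill $v_l$ in $L$ for $j\ge1$. So the Demazure module generated by $v_l$ is spanned by products of the $e_j^{(m)}$ applied to $v_l$, and it lies in $D$. The elements $(s_1s_0)^l$ are cofinal in $W$, so $D=\Mb$.
\end{proof}

We can now prove our main theorem.

\begin{mainthm}
For every $\ba\in\{0,\dots,p-1\}^{\mathcal S}$, the representation $V_\ba$ of $SL_2(F)$ is irreducible, admissible and supersingular, and $\dim V_\ba^{K_n}=\prod_\sigma d_{a_\sigma}(n)$ for all $n\ge1$.
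\end{mainthm}
\begin{proof}
The dimension formula, and with it admissibility, follows from Proposition \ref{fixed} and Corollary \ref{lieinv}.

Let $Y$ be a non-zero subrepresentation. As $I_1$ is a pro-$p$ group, $Y^{I_1}\ne0$, so $v\in Y$ by Proposition \ref{fixed}. The operators $\bigotimes_\sigma\tilde s_1$ and $\bigotimes_\sigma\tilde s_0$ are given by elements of $P_0$ and $P_1$. Hence the homogeneous vectors $\bigotimes_\sigma v_l$ lie in $Y$, and so in $\tp Y$. By Lemma \ref{leading}, $\tp Y$ is stable under $e_j^\sigma$ for all $j\ge0$ and all $\sigma$. Proposition \ref{sea} now gives $\tp Y=V_\ba$, so $Y=V_\ba$.

An irreducible admissible representation of $SL_2(F)$ or $GL_2(F)$ which is not supersingular is a character, a principal series, or a twist of the Steinberg representation, by \cite{Ab,BL}. In each case the $K_n$-fixed vectors have dimension $O(q^n)$. This is clear in the first two cases. For the third, suppose that a function $\phi$ on $\mathbb P^1(F)$ is $K_n$-invariant modulo constants. The constant $g\phi-\phi$ is zero whenever $g\in K_n$ has a fixed point, and triangular matrices generate $K_n$, so $\phi$ is invariant. By Lemma \ref{growth}, $V_\ba$ grows faster than this, so it is supersingular.
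\end{proof}

\section{A vanishing theorem}\label{sec:van}

It remains to prove Proposition \ref{vanishing}. We use Kempf's Grothendieck--Cousin complex \cite{Ke} on Kashiwara's thick flag scheme \cite{Kas}, followed by an estimate of weights along the strata, of the kind used by Teleman in \cite{Te}.

In this section all schemes are over $k$. Let $H$ be the maximal torus of the Kac--Moody group, and let $\Mb^\vee$ be the graded dual of $\Mb$. We need the following facts, due to Kashiwara, Mathieu and Kato. They are collected, for arbitrary characteristic, in Section 1 of \cite{Kat}.

\begin{enumerate}
\item The thick flag scheme $\mathbb X$ has compatible actions of $N^-$ and of the normaliser of $H$. It has $H$-fixed points $x_w$ for $w\in W$, and an equivariant line bundle $\mathcal L$ with $H^0(\mathbb X,\mathcal L)=\Mb^\vee$.
\item $\mathbb X$ is the disjoint union of the orbits $O^w=N^-x_w$, and $\overline{O^w}=\bigcup_{y\ge w}O^y$. The orbit $O^e$ is open and isomorphic to $N^-$, and its translates $\Omega_w=wO^e$ cover $\mathbb X$.
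\item The Schubert varieties $X_y\subseteq\mathbb X$ are projective and stable under the positive root subgroups. They increase with $y$, and their union is dense. We have $H^i(X_y,\mathcal L)=0$ for $i>0$, and $H^0(X_y,\mathcal L)$ is dual to the Demazure submodule of $\Mb$ attached to $y$.
\end{enumerate}

Let $\Phi_w=\{\beta>0\mid w^{-1}\beta<0\}$. This set has $\ell(w)$ elements, with sum $\rho-w\rho$. Let $N_w^\pm\subseteq N^\pm$ be the subgroups with roots $\pm\Phi_w$, and let $N^w=N^-\cap wN^-w^{-1}$. The product decompositions $N^-=N^wN_w^-$ and $wN^-w^{-1}=N_w^+N^w$ give
\[ O^w\cong N^-/N_w^-\cong N^w,\qquad \Omega_w\cong N_w^+\times O^w,\qquad \Omega_w\cap X_y\cong N_w^+\times(O^w\cap X_y). \]
The last of these holds because $X_y$ is $N_w^+$-stable.

Filter $\mathbb X$ by the closed sets $\bigcup_{\ell(w)\ge j}O^w$. The associated Cousin complex of $\mathcal L$ is a complex of rational $HN^-$-modules, with terms
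\[ C^j=\bigoplus_{\ell(w)=j}C_w,\qquad C_w=H^{\ell(w)}_{O^w}(\Omega_w,\mathcal L). \]

\begin{lem}\label{cousin}
The complex $0\to\Mb^\vee\to C^0\to C^1\to\cdots$ is exact.
\end{lem}
\begin{proof}
Let $z_\beta$, for $\beta\in\Phi_w$, be coordinates on $N_w^+$ of weights $-\beta$. They form a regular sequence cutting out $O^w$ in the affine scheme $\Omega_w$. On $\Omega_w$ the bundle $\mathcal L$ is trivialised by a section of weight $-w\lambda$. So, as an $H$-module,
\begin{equation}\label{local}
C_w\cong k_{-w\lambda}\otimes\bigotimes_{\beta\in\Phi_w}z_\beta^{-1}k[z_\beta^{-1}]\otimes k[O^w].
\end{equation}
Its weight spaces are finite-dimensional, and its weights are at least $\rho-w(\lambda+\rho)$. Hence a given weight occurs in only finitely many $C_w$.

The $z_\beta$ also form a regular sequence cutting out $O^w\cap X_y$ in $\Omega_w\cap X_y$, whenever this is non-empty. So the local cohomology of $\mathcal L|_{X_y}$ along $O^w\cap X_y$ is concentrated in degree $\ell(w)$. It follows that the Cousin complex $C^\bullet(X_y)$ of the induced finite filtration of $X_y$ computes $H^*(X_y,\mathcal L)$. Its terms are given by \eqref{local}, with $k[O^w]$ replaced by $k[O^w\cap X_y]$.

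The union of the $X_y$ is dense in the reduced scheme $\Omega_w$. So the kernels of $k[O^w]\to k[O^w\cap X_y]$ decrease with $y$ and have zero intersection. Thus, in any given weight, the restriction map $C^\bullet\to C^\bullet(X_y)$ is an isomorphism for all large $y$. The same is true of $\Mb^\vee\to H^0(X_y,\mathcal L)$. The lemma now follows from fact 3.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanishing}]
The weight $\mu$ part of the bar complex $(\mathcal D_+^-)^{\otimes i}\otimes M$ is a bounded complex of finite free $R$-modules. So it is enough to show that it is exact after tensoring with $k$. Its $k$-dual computes $H^*(N^-,\Mb^\vee)_{-\mu}$. By Lemma \ref{cousin}, it suffices to show that $H^*(N^-,C_w)_{-\mu}=0$ for every $w$.

Filter $C_w$ by the submodules killed by the powers of the ideal of $O^w$. The graded pieces are the sections of the equivariant vector bundles $\mathcal L\otimes\det\mathcal N\otimes(S^m\mathcal N^*)^*$ on $O^w\cong N^-/N_w^-$, where $\mathcal N$ is the normal bundle. Each is therefore induced from its fibre $Q_m$ at $x_w$, whose weights lie in
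\[ \rho-w(\lambda+\rho)+\sum_{\beta\in\Phi_w}\mathbb Z_{\ge0}\,\beta. \]
Since $O^w$ is affine, Shapiro's lemma identifies its $N^-$-cohomology with $H^*(N_w^-,Q_m)$. This is computed by the complex $Q_m\otimes k[N_w^-]^{\otimes i}$, whose weights lie in the same set.

So if $H^*(N^-,C_w)_{-\mu}\ne0$, then $\mu+\rho=w(\lambda+\rho)-\sum_{\beta\in\Phi_w}m_\beta\beta$ with all $m_\beta\ge0$. As $\mu$ is dominant and $w^{-1}\beta<0$ for $\beta\in\Phi_w$, we find
\[ \mu+\rho\ \ge\ w^{-1}(\mu+\rho)\ \ge\ \lambda+\rho. \]
This contradicts $\mu<\lambda$.
\end{proof}

\section{Gelfand--Kirillov dimension}\label{sec:gk}

We finish by deducing the three corollaries.

\begin{proof}[Proof of Corollary \ref{trans}]
Since $q=p^{|\mathcal S|}$, the asymptotic formula and the bound $\gamma_p>1$ follow from Theorem \ref{main} and Lemma \ref{growth}.

Let $\zeta=\exp(\pi i/\kappa)$. Then $p^{\gamma_p}=\kappa/((1-\zeta)(1-\zeta^{-1}))$ is algebraic. Both $\kappa$ and $1-\zeta$ divide $2\kappa$, which is prime to $p$, so $p^{\gamma_p}$ is a unit at every prime above $p$. As $\gamma_p\ne0$, it follows that $\gamma_p$ is irrational. By the Gelfond--Schneider theorem, $p^\gamma$ is transcendental for every irrational algebraic number $\gamma$. Hence $\gamma_p$ is transcendental.

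Finally, $V_\ba^{I_1}$ is a line, so $V_\ba^{K_n}$ embeds in $k[I_1/K_n]$, which has dimension $q^{3n-2}$. So $\gamma_p\le3$, and equality is excluded by irrationality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gl2}]
Let $G^+\le GL_2(F)$ be the subgroup of index two on which the determinant has even valuation. Since $p$ is odd,
\[ G^+=\big(SL_2(F)\rtimes\{\diag(u,1)\mid u\in\mathbb F_q^\times\}\big)\times Z', \]
where $Z'$ is the group of scalars in $t^{\mathbb Z}(1+t\mathbb F_q[[t]])$. Let $Z'$ act trivially on $V_\ba$. Let $\diag(u,1)$ act by $\sigma(u)^{(a_\sigma+h_0)/2}$ on the factor indexed by $\sigma$. By the formulas of Lemma \ref{action}, this extends $V_\ba$ to a smooth representation of $G^+$. Let $\widetilde V_\ba$ be its induction to $GL_2(F)$. A scalar $u\in\mathbb F_q^\times$ acts by $\prod_\sigma\sigma(u)^{a_\sigma}$, so the central character is trivial when $\ba=0$.

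On restriction to $G^+$, $\widetilde V_\ba$ is the sum of $V_\ba$ and its conjugate by $\eta$. By the definition of $\varphi_1$, this conjugate is isomorphic over $SL_2(F)$ to $V_{\ba^*}$, where $a_\sigma^*=p-1-a_\sigma$. The $n$-th congruence subgroup of $GL_2$ is the product of that of $SL_2$ with a subgroup of $Z'$, so the dimension formula follows from Theorem \ref{main}.

For irreducibility it is enough to show that the two summands are not isomorphic over $G^+$. By Proposition \ref{fixed}, $V_\ba^{K_1}$ is the irreducible representation $\bigotimes_\sigma(\operatorname{Sym}^{a_\sigma}k^2)^\sigma$ of $SL_2(\mathbb F_q)$, and this determines $\ba$. So an isomorphism would force $a_\sigma=(p-1)/2$ for all $\sigma$. But then $\diag(u,1)$ acts on the $I_1$-fixed line by the quadratic character in the first summand, and trivially in the second. Thus $\widetilde V_\ba$ is irreducible. It is supersingular by the growth argument in the proof of Theorem \ref{main}.
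\end{proof}

\begin{proof}[Proof of Corollary \ref{split}]
Let $\mathbf P$ be the standard parabolic subgroup attached to one simple root, and let $\mathbf M$ be its Levi subgroup. Then $\mathbf M$ is the product of a split torus with one of $SL_2$, $GL_2$ and $PGL_2$. Let $Y$ be the inflation to $\mathbf M(F)$ of $V_0$ in the first case, and of $\widetilde V_0$ in the other two.

By the classification of Abe, Henniart, Herzig and Vign\'eras \cite{AHHV}, the parabolic induction of an irreducible admissible supersingular representation of $\mathbf M(F)$ is irreducible and admissible, provided that $\beta^\vee(F^\times)$ acts non-trivially on it for every simple root $\beta$ outside $\mathbf M$. Let $\chi$ be the sum of the roots in the unipotent radical of $\mathbf P$. It is a character of $\mathbf M$ which pairs non-trivially with each such $\beta^\vee$. So the condition holds for the twist $Y'=Y\otimes z^{\operatorname{val}\circ\chi}$, for all but finitely many $z\in k^\times$. Let $V$ be the parabolic induction of such a twist.

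By the Iwasawa decomposition,
\[ \dim V^{K_n}=\big|(\mathbf P\backslash\mathbf G)(\mathbb F_q[t]/t^n)\big|\cdot\dim Y^{K_n\cap\mathbf M(F)}. \]
The variety $\mathbf P\backslash\mathbf G$ is smooth of dimension $N-1$. So $\dim V^{K_n}$ is asymptotic to a positive multiple of $q^{(\gamma_p+N-1)n}$.

Given $x$ and $r$, there is an integer $s$ with $K_{n+s}\subseteq G_{x,r+n}\subseteq K_{n-s}$ for all large $n$. Hence $\dim V^{G_{x,r+n}}$ lies between two positive multiples of $q^{(\gamma_p+N-1)n}$. If it were eventually a polynomial in $p^n$, then $\gamma_p$ would be rational, contradicting Corollary \ref{trans}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Ab} R. Abdellatif, \emph{Classification des repr\'esentations modulo $p$ de $SL(2,F)$}, Bull. Soc. Math. France 142 (2014).

\bibitem{AHHV} N. Abe, G. Henniart, F. Herzig and M.-F. Vign\'eras, \emph{A classification of irreducible admissible mod $p$ representations of $p$-adic reductive groups}, J. Amer. Math. Soc. 30 (2017).

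\bibitem{BL} L. Barthel and R. Livn\'e, \emph{Irreducible modular representations of $GL_2$ of a local field}, Duke Math. J. 75 (1994).

\bibitem{BHHMS} C. Breuil, F. Herzig, Y. Hu, S. Morra and B. Schraen, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for $GL_2$}, Invent. Math. 234 (2023).

\bibitem{DL} A. Dotto and B. V. Le Hung, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for inner forms of $GL_2$}, arXiv:2604.15164.

\bibitem{EP} M. Emerton and V. Pa\v sk\=unas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. 7 (2020).

\bibitem{FKLMM} B. Feigin, R. Kedem, S. Loktev, T. Miwa and E. Mukhin, \emph{Combinatorics of the $\widehat{\mathfrak{sl}}_2$ spaces of coinvariants}, Transform. Groups 6 (2001); arXiv:math-ph/9908003.

\bibitem{FS} B. Feigin and A. Stoyanovsky, \emph{Quasi-particles models for the representations of Lie algebras and geometry of flag manifold}, arXiv:hep-th/9308079.

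\bibitem{Ga1} H. Garland, \emph{The arithmetic theory of loop algebras}, J. Algebra 53 (1978).

\bibitem{Ga2} H. Garland, \emph{The arithmetic theory of loop groups}, Publ. Math. IH\'ES 52 (1980).

\bibitem{HV} G. Henniart and M.-F. Vign\'eras, \emph{Representations of $GL_n(D)$ near the identity}, arXiv:2305.06581.

\bibitem{Ja} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem{Kac} V. Kac, \emph{Infinite-dimensional Lie algebras}, 3rd ed., Cambridge Univ. Press, 1990.

\bibitem{Kas} M. Kashiwara, \emph{The flag manifold of Kac--Moody Lie algebra}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

\bibitem{Kat} S. Kato, \emph{Frobenius splitting of thick flag manifolds of Kac--Moody algebras}, Int. Math. Res. Not. (2020); arXiv:1707.03773.

\bibitem{Ke} G. Kempf, \emph{The Grothendieck--Cousin complex of an induced representation}, Adv. Math. 29 (1978).

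\bibitem{Ku} S. Kumar, \emph{Kac--Moody groups, their flag varieties and representation theory}, Birkh\"auser, 2002.

\bibitem{Lai} C.-J. Lai, \emph{On Weyl modules over affine Lie algebras in prime characteristic}, arXiv:1310.3696.

\bibitem{LP} J. Lepowsky and M. Primc, \emph{Structure of the standard modules for the affine Lie algebra $A_1^{(1)}$}, Contemp. Math. 46, 1985.

\bibitem{Ma1} O. Mathieu, \emph{Formules de caract\`eres pour les alg\`ebres de Kac--Moody g\'en\'erales}, Ast\'erisque 159--160 (1988).

\bibitem{Ma2} O. Mathieu, \emph{Construction d'un groupe de Kac--Moody et applications}, Compositio Math. 69 (1989).

\bibitem{MP} A. Meurman and M. Primc, \emph{Annihilating fields of standard modules of $\mathfrak{sl}(2,\mathbb C)^\sim$ and combinatorial identities}, Mem. Amer. Math. Soc. 137 (1999).

\bibitem{Mo} S. Morra, \emph{Invariant elements for $p$-modular representations of $GL_2(\mathbb Q_p)$}, Trans. Amer. Math. Soc. 365 (2013).

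\bibitem{Pa} V. Pa\v sk\=unas, \emph{Coefficient systems and supersingular representations of $GL_2(F)$}, M\'em. Soc. Math. Fr. 99 (2004).

\bibitem{Se} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{So} R. Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $GL_2$ and quaternion units}, arXiv:2602.08856.

\bibitem{Te} C. Teleman, \emph{Borel--Weil--Bott theory on the moduli stack of $G$-bundles over a curve}, Invent. Math. 134 (1998).

\bibitem{Vi} M.-F. Vign\'eras, \emph{Representations of $p$-adic groups over coefficient rings}, arXiv:2205.02019.

\end{thebibliography}
\end{document}
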